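# Non-collision singularities of almost full Hausdorff dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the planar Newtonian four-body problem with one heavy body and three light bodies of suitable mass ratios. The initial conditions of non-collision singularities are known to form a null set. We show that on every energy surface the Hausdorff codimension of this set tends to zero with the light masses. So non-collision singularities can be more abundant than binary collisions. The same holds for superhyperbolic motions.

**Contents**

1. Introduction
2. Notation
3. Close encounters
4. Nondeterministic Kepler dynamics
5. Long excursions
6. Reflection by the fourth body
7. Hausdorff dimension

## 1 Introduction

**Motivation:** In a non-collision singularity of the $n$-body problem, bodies reach infinity in finite time. Knauf and Quaschner [KQ] proposed nondeterministic particle systems as a kinematic model of such solutions, with the aim of measuring the set $\mathrm{NC}$ of their initial conditions. Two kinds of results about this set are available.

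- It can be non-empty. After the collinear example of Mather and McGehee [MM], which contains binary collisions, this was shown by Xia [Xia] for five bodies. For four bodies in the plane it was shown by Xue [Xue] and by Gerver, Huang and Xue [GHX].
- For four bodies it has measure zero, see Saari [Sa] and Fleischer [Fl]. Quaschner [Qu] extends this to systems whose unbounded subsystems consist of four bodies. The general case is the first problem on the list of Simon [Si].

In a non-collision singularity infinitely many ever smaller targets must be hit. So one might expect $\mathrm{NC}$ to be very thin. One might even hope to solve Simon's problem by covering it with countably many submanifolds of positive codimension, as one can do for binary collisions.

We show that this is impossible. For the planar four-body problem with masses $1,\mu,\mu,M\mu$, where $M$ is large and fixed and $\mu$ is small, every energy surface $\Sigma_h$ satisfies
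$$\dim_H(\mathrm{NC}\cap\Sigma_h)\ \ge\ 11-\frac{C}{|\log\mu|}\,. \tag{1.1}$$
Here $\dim\Sigma_h=11$, and the binary collision orbits fill a set of dimension 10. Thus the measure zero theorem for four bodies cannot be improved to a dimension bound that is uniform in the masses. We are not aware of an earlier lower bound for $\dim_H\mathrm{NC}$ that reaches the dimension of the binary collisions.

The estimate also holds for superhyperbolic motions. These have no asymptotic velocity, a phenomenon whose improbability was studied by Knauf [Kn].

**1.1 Example (the solutions constructed below).** Body 0 is a sun, bodies 1 and 2 move around it, and body 3 is far away and recedes. One *stage* of the motion runs as follows.

- Body 2 is a comet and returns many times, each time after about $\mu^{-3/2}$ revolutions of body 1. This part produces the dimension.
- A chain of close encounters of bodies 1 and 2 puts body 1 on a small circle and sends body 2 towards body 3.
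- Body 2 bounces off body 3, comes back, and is captured by a close encounter with body 1.

Every stage multiplies the velocities by a factor $\lambda>1$. On a large scale one sees the nondeterministic three-particle motion with a messenger of [KQ, Section 3.3]. ◇

Several ideas are borrowed. Acceleration by nearly elastic encounters of two light bodies is due to Gerver [Ge] and underlies [Xue]. A single body serves as a mirror in [MM]. Chains of close encounters are Poincaré's solutions of the second species, see Bolotin and Negrini [BN] and the degenerate billiards of Bolotin [Bo]. The return map of the comet is a form of the Kepler map of Petrosky [Pe]. Reproducing a class of curves in the presence of neutral directions is the principle of the blenders of Bonatti and Díaz [BD]. The closest analogue of (1.1) is the theorem of Gorodetski and Kaloshin [GK] on oscillatory motions in restricted three-body problems, which is proved by different means.

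**Contents:** Section 2 fixes notation. In Section 3 we show that a close encounter turns a curve of initial conditions into a *fan*, a curve along which the outgoing direction varies and all other data are nearly constant.

For $\mu\to0$ this gives a nondeterministic dynamics of two Kepler ellipses. In Section 4 we prove that it is transitive for given negative energy and positive angular momentum. So no special chain of encounters has to be computed.

In Section 5 the comet splits one fan into very many, with little loss. Section 6 treats the flight to body 3 and back. In Section 7 we combine these steps and prove (1.1), see Theorem 7.1.

## 2 Notation

### 2.1 Phase flow

We identify the plane with $\mathbb C$, write $a\cdot b$ and $a\wedge b$ for the inner product and the determinant, and set $F(x):=-x/|x|^3$. The bodies have positions $q_0,\dots,q_3$ and masses $1,\mu,\mu,M\mu$. The gravitational constant is one.

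In the center of mass frame, phase space has dimension 12. We set $\Sigma_h:=H^{-1}(h)$ for the total energy $H$. With the escape time $T^+$,
$$\mathrm{NC}:=\{T^+<\infty,\ \lim_{t\nearrow T^+}\|q(t)\|=\infty\},\qquad \mathrm{SH}:=\{T^+=\infty,\ \lim_{t\to\infty}\|q(t)\|/t=\infty\}.$$
The *scaling*
$$q(t)\mapsto\lambda^2q(\lambda^{-3}t) \tag{2.1}$$
maps solutions to solutions. It divides velocities by $\lambda$ and energies by $\lambda^2$, and multiplies angular momenta by $\lambda$.

Until the last step of Section 7, we continue solutions through isolated binary collisions by Levi-Civita regularisation. We use two standard consequences.

- The flow between collision-free states is smooth in time, state and masses, as long as the colliding pair has positive total mass.
- The regularised collision states have codimension two. So the orbits through them fill a subset of $\Sigma_h$ of Hausdorff dimension 10.

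Constants $C$, and those implicit in $O(\cdot)$ and $\asymp$, are independent of $\mu$ unless $\mu$ has been fixed. Constants $C_\mu$ may depend on it. "For small $\mu$" means below a threshold that may depend on all previous choices.

### 2.2 The inner system

Bodies 0, 1, 2 form the *inner system*. Body 3 is absent until Section 6. Set $x_j:=q_j-q_0$, $x:=\frac12(x_1+x_2)$, $y:=\frac12(x_2-x_1)$ and $V:=\dot x$. The inner flow $\Phi^\mu$ is given by
$$\ddot x=(\tfrac12+\mu)\big(F(x+y)+F(x-y)\big),\qquad \ddot y=\tfrac\mu4F(y)+G(x,y), \tag{2.2}$$
with $G:=\frac12(F(x+y)-F(x-y))$. Its energy and angular momentum, divided by $2\mu$, are
$$E^\mu=\frac{|V|^2}{2(1+2\mu)}+\frac{|\dot y|^2}2-\frac\mu{4|y|}-\frac1{2|x+y|}-\frac1{2|x-y|},\qquad \ell^\mu=\frac{x\wedge V}{1+2\mu}+y\wedge\dot y .$$

The *decoupled* flow $\Phi^0$ consists of two Kepler motions. An **encounter** is a state $c=(x,V,W)$ of it with $y=0$, $x\ne0$ and $\dot y=W\neq0$. We write $c=(s,\beta)$, with the **site** $s:=(x,V,|W|)$ and $\beta:=\arg W$. The quantities
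$$E:=\tfrac12|V|^2+\tfrac12|W|^2-1/|x|,\qquad \ell:=x\wedge V$$
depend only on the site. The two Kepler orbits have energies and angular momenta
$$E_{1,2}=E\mp V\cdot W,\qquad \ell_{1,2}=\ell\mp k,\qquad k:=x\wedge W. \tag{2.3}$$
We call $c$ **elliptic** if $E_1,E_2<0$.

Let the first encounter of a state $p$ be $c_0$, at time $t_0$. Near $(t_0,c_0)$ the immersion $(t,c)\mapsto\Phi^0_{-t}(c)$ parametrises a hypersurface $\mathcal H\ni p$. A curve through $p$ **leads transversally to** $c_0$ if it is transversal to $\mathcal H$ at $p$. Equivalently, the variation $\delta y$ that it induces at time $t_0$ is not parallel to $W$.

If $V\wedge W\ne0$, the two conics cross transversally. Then $\mathcal H$ is the regular zero set of the difference of the times at which the bodies pass the crossing point.

### 2.3 Fans

Let $c=(s,\beta)$ and $\beta^+\notin\beta+\pi\mathbb Z$. The equation $\ddot y=\frac\mu4F(y)$ has a unique hyperbola with asymptotic velocities $W$ and $|W|e^{i\beta^+}$. Its angular momentum is
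$$b=\frac{\mu}{4|W|}\cot\frac{\beta^+-\beta}2 . \tag{2.4}$$
Its pericentre state, together with $(x,V)$, is an inner state $\pi_\mu(c,\beta^+)$. There $(E^\mu,\ell^\mu)=(E,\ell)+O(\mu)$, locally uniformly in $(c,\beta^+)$.

**2.1 Definition.**

- An **$\epsilon$-fan with centre** $c=(s,\beta)$ is a $C^1$ curve $\beta^+\mapsto\pi_\mu(\tilde c(\beta^+),\beta^+)$ with $|\tilde c-c|+|\tilde c'|\le\epsilon/2$. It is defined on the two arcs $\mathrm{dist}(\beta^+,\beta+\pi\mathbb Z)\ge\epsilon$.
- An **$\epsilon$-fan near** $c$ is an $\epsilon$-fan whose centre has distance less than $\epsilon$ from $c$.
- A curve $\gamma$ **generates** a curve $\tilde\gamma$ if $\tilde\gamma(\tilde\sigma)$ is the image of $\gamma(\sigma(\tilde\sigma))$ under the flow at time $t(\tilde\sigma)>0$, where $t$ and $\sigma$ are $C^1$ and $\sigma$ is injective. The **stretching** is $1/|\sigma'|$.

## 3 Close encounters

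**3.1 Lemma (leaving an encounter).** Let $c=(s,\beta)$, $\beta^+\notin\beta+\pi\mathbb Z$ and $t>0$. Assume that the decoupled orbit of $(s,\beta^+)$ has no encounter in $(0,t]$ and is collision-free at time $t$. Then
$$\Phi^\mu_t\circ\pi_\mu(c,\beta^+)\to\Phi^0_t(s,\beta^+)\qquad(\mu\to0),$$
locally in $C^1$ with respect to $(t,c,\beta^+)$. The same holds for $t<0$, with $c$ in place of $(s,\beta^+)$.

**Proof:** It suffices to treat small $t>0$, since afterwards the perturbation is regular.

Put $y=\mu Y$ and use the time $t/\mu$. For fixed $K$, the data $(x,V,Y,\dot y)$ at $t=K\mu$ converge in $C^1$ to those of the hyperbola of $Y''=\frac14F(Y)$, with $(x,V)$ constant. On that hyperbola $Y(K)/K$ and $Y'(K)$ converge in $C^1$ to $|W|e^{i\beta^+}$ as $K\to\infty$.

For $t\ge K\mu$ we use $|G|\le C|y|$ and $|\delta G|\le C(|\delta y|+|y||\delta x|)$. Since $\int_{K\mu}^\infty\mu t^{-2}dt=1/K$, a continuity argument gives $|y|\asymp t$. Gronwall's inequality then bounds $|\delta y|/t+|\delta\dot y|+|\delta x|+|\delta V|$, uniformly in large $K$.

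So the terms containing $\mu$ in (2.2) and in its linearisation are $O(\mu t^{-2})$, with integral $O(1/K)$. We compare with the decoupled equations and let $\mu\to0$, then $K\to\infty$. □

**3.2 Lemma (creation of fans).** Let the $C^1$ curve $\gamma_0$ lead transversally to $c_0$, and let $U$ be a neighbourhood of $c_0$. There is an $\epsilon>0$ such that the following holds for every $\epsilon'>0$ and small $\mu$.

Every curve $\gamma$ that is $\epsilon$-close to $\gamma_0$ in $C^1$ generates an $\epsilon'$-fan with centre in $U$. The stretching lies between $4$ and $e^{C/\mu}$.

**Proof:** Fix a small $\delta>0$. Restrict $\gamma_0$ to a short interval and take $\epsilon$ small. Then every $\gamma$ crosses $\mathcal H$ once and uniformly transversally, and its ends stay away from $\mathcal H$. The encounter $c$ of the crossing point lies in $U$.

- *Closest approach.* Follow an orbit of $\Phi^\mu$ from time $t_0-\delta$ on, and set $e:=\frac12|\dot y|^2-\frac{\mu}{4|y|}$. Then
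$$\dot e=O(|y||\dot y|),\qquad \tfrac{d}{dt}\,y\cdot\dot y=2e+\tfrac\mu{4|y|}+O(|y|^2).$$
So $e$ stays near $\frac12|W|^2$, and $|y|$ has a unique minimum before time $t_0+\delta$. The value $b$ of $y\wedge\dot y$ at this minimum is continuous along $\gamma$.

- *Range of directions.* Away from $\mathcal H$, $b$ converges uniformly to its decoupled value. That value vanishes exactly on $\mathcal H$ and changes sign there. So for any $B>1$ there are two parameter intervals on which $\pm b$ runs through $[\mu/B,B\mu]$, and they shrink to the crossing point as $\mu\to0$.

  On them $\gamma=\Phi^\mu_{-t}\circ\pi_\mu(\tilde c,\beta^+)$, with $(t,\tilde c,\beta^+)$ in a compact set. Lemma 3.1 gives $\tilde c-c\to0$. By (2.4), $\beta^+$ covers the two arcs of an $\epsilon'$-fan if $B$ is large.

- *Slope.* Differentiating along $\gamma$ and using Lemma 3.1, we get
$$\gamma'=v+o\big(|t'|+|\tilde c'|+|(\beta^+)'|\big).$$
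Here $v$ is tangent to $\mathcal H$ and $|v|\asymp|t'|+|\tilde c'|$. By transversality $|\gamma'-v|\ge(1+|t'|+|\tilde c'|)/C$. Hence $1+|\tilde c'|=o(|(\beta^+)'|)$. So we obtain an $\epsilon'$-fan, and the stretching tends to infinity.

- *Upper bound.* With time measured from the closest approach, the proof of Lemma 3.1 gives $|y|\ge(\mu+|t|)/C$ near it. So $\int\mu|y|^{-3}dt\le C/\mu$. Gronwall's inequality bounds the derivative of the flow by $e^{C/\mu}$. The passage to the coordinates $(\tilde c,\beta^+)$ costs only a power of $1/\mu$. □

## 4 Nondeterministic Kepler dynamics

A fan lets us choose the outgoing direction at an encounter. We now determine which sites can be reached by repeating this choice. For $E<0<\ell$ let $\Omega_{E,\ell}$ be the set of sites with these invariants.

**4.1 Definition.** An angle $\beta$ is **admissible** at $s\in\Omega_{E,\ell}$ if $(s,\beta)$ is elliptic, $\ell_1\ell_2\ne0$ and $V\wedge W\ne0$. The two ellipses then have exactly one further common point. Placing both bodies there gives an encounter $(\hat s,\hat\beta)$. We call $s\to\hat s$ a **move**.

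The second point exists because the difference of the inverse radii of the ellipses is a trigonometric polynomial of degree one in the polar angle. It has one simple zero, and hence exactly one more, which is simple too. In particular $\hat\beta$ is admissible at $\hat s\in\Omega_{E,\ell}$ and gives the reverse move.

By (2.3) every site has admissible angles, near those with $W\perp V$. A move ignores whether the bodies reach the second point simultaneously. Lemma 4.3 will take care of that.

**4.2 Lemma (transitivity).** Any two sites in $\Omega_{E,\ell}$ are joined by a finite chain of moves.

**Proof:** By scaling we assume $\ell=1$.

- *Coordinates.* Write $x=re^{i\phi}$ and $g:=V-ie^{i\phi}$. Then
$$1/r=1+g\cdot ie^{i\phi},\qquad |W|^2=1+2E-|g|^2 .$$
So $(\phi,g)$ identifies $\Omega_{E,1}$ with the product of a circle and an open disc, which is connected. As moves are reversible, it suffices to show that every site can be joined to all nearby sites.

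- *Formula for a move.* Let $V_r,W_r$ be the radial components. At polar angle $\phi+\varphi$ the inverse radius of ellipse $j$ is
$$\ell_j^{-2}(1-\cos\varphi)+r^{-1}\cos\varphi-\ell_j^{-1}(V_r\mp W_r)\sin\varphi .$$
Along that ellipse, $\dot x_j-ie^{i\arg x_j}/\ell_j$ is constant. With $\ell_{1,2}=1\mp k$ we obtain
$$\cot\frac{\hat\phi-\phi}2=\frac{2k}{(V_rk-W_r)(1-k^2)},\qquad \hat g=g+\frac{ik^2}{1-k^2}\big(e^{i\hat\phi}-e^{i\phi}\big). \tag{4.1}$$

- *Round trips.* Move from $s$ to $\hat s$ with angle $\beta$, and then move on with angle $\hat\beta+\sigma$. For $\sigma=0$ we return to $s$. Let $Z(\beta)\in T_s\Omega_{E,1}$ be the derivative of the end point at $\sigma=0$.

  By (4.1), $Z$ is a rational function of $(\cos\beta,\sin\beta)$. So a linear relation between its three components on the admissible set would hold for all $\beta$.

  We exclude this by expanding at $k=0$, whether or not that angle is admissible. Rotate so that $\phi=0$ at $s$. For $k=0$ we have $\hat g=g$, and $\hat W$ is radial and non-zero. So at fixed $\hat s$ we can use $k$ instead of $\sigma$ as the parameter. Applied to the reverse move, (4.1) gives
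$$e^{i\hat\phi}=-1+4ik/\hat W_r+O(k^2),\qquad \partial_k\phi=4/\hat W_r+O(k),$$
$$\partial_kg=\frac{2ik}{(1-k^2)^2}\big(1-e^{i\hat\phi}\big)-\frac{k^2}{1-k^2}\,\partial_k\phi .$$
Thus $\operatorname{Im}\partial_kg=4k+O(k^2)$ and $\operatorname{Re}\partial_kg=4k^2/\hat W_r+O(k^3)$. The components of $Z$ vanish to the exact orders 0, 1 and 2. So they are linearly independent functions.

Hence $Z(\beta_1),Z(\beta_2),Z(\beta_3)$ are independent for suitable admissible angles. By the inverse function theorem, the composition of these three round trips reaches a neighbourhood of $s$. □

**4.3 Lemma (timing).** Fix $s\in\Omega_{E,\ell}$. For a dense set of admissible $\beta$, the next encounter on the decoupled orbit of $(s,\beta)$ is $(\hat s,\hat\beta)$, and for small $t>0$ the curve $\Phi^0_t(s,\cdot)$ leads transversally to it.

**Proof:** Take a compact interval $I$ of admissible angles. Let $T_1,T_2$ be the periods, and $t_1,t_2$ the times of first passage through the second common point. The bodies meet there if and only if one of the analytic functions
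$$f_n:=(t_1+nT_1-t_2)/T_2=f_0+np,\qquad p:=T_1/T_2,\quad n\in\mathbb N_0,$$
has a value in $\mathbb N_0$. By (2.3) and $V\wedge W\ne0$, we have $p'\neq0$ on $I$.

- *No $f_n$ is identically equal to an element of $\mathbb N_0$.* Suppose otherwise. Let $a_j$ be the semi-major axes, and $\vartheta_j$ the increments of the eccentric anomalies up to that meeting. By Kepler's equation the travel time of body $j$ is $a_j^{3/2}\vartheta_j$, minus $a_j$ times the increment of $x_j\cdot\dot x_j$. So $p\vartheta_1-\vartheta_2$ is an algebraic function of $\tan\frac\beta2$.

  The classical identity
$$a_j\ell_j^2\sin^2\tfrac{\vartheta_j}2=r\hat r\sin^2\tfrac{\hat\phi-\phi}2 \tag{4.2}$$
shows that $e^{i\vartheta_j}$ and $\vartheta_j'$ are algebraic. Differentiating $p\vartheta_1-\vartheta_2$, we see that $\vartheta_1$ is algebraic, and then so is $\vartheta_2$. A non-constant algebraic function has no algebraic logarithm. So both $\vartheta_j$ are constant.

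  Now (4.2) gives, for some $C>0$ and all $\beta$,
$$(E+V\cdot W)(\ell-k)^2=C\,(E-V\cdot W)(\ell+k)^2 .$$
The third Fourier coefficient of $(V\cdot W)k^2$ is non-zero. So $C=-1$, a contradiction.

- *Choice of the angle.* There is an $n_0$ with $f_n'\ne0$ on $I$ for all $n\ge n_0$. By the first step we can shrink $I$ so that $f_n(I)\cap\mathbb N_0=\emptyset$ for $n<n_0$. For large $n$ there is a $\beta\in I$ with $f_n(\beta)\in\mathbb N_0$.

  For this $\beta$ the next encounter occurs at the second point. Indeed, an earlier encounter at the starting point would make the motion periodic, and then the encounter at the second point would already occur within the first period. The next encounter therefore belongs to an index $\ge n_0$, so it is transversal. □

**4.4 Definition.** We write $c\rightsquigarrow c'$ if for every neighbourhood $U$ of $c'$ there is an $\epsilon>0$ with the following property. For every $\epsilon'>0$ and small $\mu$, each $\epsilon$-fan near $c$ generates an $\epsilon'$-fan with centre in $U$, by a number of applications of Lemma 3.2 that is independent of $\mu$.

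Since $\epsilon$ does not depend on $\epsilon'$, this relation is transitive, and errors do not accumulate when it is iterated.

**4.5 Proposition (steering).** Let $c$ be an encounter with $E<0<\ell$. The sites of the elliptic encounters $c'$ with $c\rightsquigarrow c'$ are dense in $\Omega_{E,\ell}$.

**Proof:** Let $c=(s,\beta_0)$, and let $\beta\notin\beta_0+\pi\mathbb Z$ be as in Lemma 4.3. By Lemmas 3.1 and 3.2 we have $c\rightsquigarrow(\hat s,\hat\beta)$, and this encounter is elliptic. Admissibility is an open condition and moves are continuous. So every chain from Lemma 4.2 can be approximated, one move after the other, by such steps. □

## 5 Long excursions

### 5.1 A linear estimate

The next lemma is used both for the comet and for the flight to body 3. Part 1 applies to outgoing motion. Part 2, with time reversed, applies to incoming motion.

**5.1 Lemma.** Let $D(t)$ be a bounded matrix function on $[R,T]$, with $R\ge1$, and assume
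$$|\dot\xi-D\eta|\le t\,a(t)\big(|\xi|+t|\eta|\big),\qquad|\dot\eta|\le a(t)\big(|\xi|+t|\eta|\big).$$
Set $\alpha:=\int_R^Ta\,dt$ and $\kappa:=\int_R^Tta\,dt$. For small $\kappa$ the following holds, with constants depending only on $\sup|D|$.

1. We have $|\eta(t)-\eta(R)|\le C\big(\alpha|\xi(R)|+\kappa|\eta(R)|\big)$ and
$$\Big|\xi(t)-\xi(R)-\int_R^tD\,\eta(R)\Big|\le C\kappa t\big(|\xi(R)|/R+|\eta(R)|\big).$$
2. With $m:=|\xi(T)|+T|\eta(T)|$ we have $|\eta(t)-\eta(T)|\le C\alpha m$ and
$$\Big|\xi(t)-\xi(T)+\int_t^TD\,\eta(T)\Big|\le C\kappa m .$$

**Proof:**

1. Let $Y:=\sup|\eta|$. Gronwall's inequality gives $|\xi(t)|\le C(|\xi(R)|+tY)$. So $|\eta(t)-\eta(R)|\le C(\alpha|\xi(R)|+\kappa Y)$, which implies the first bound. Inserting it into the inequality for $\dot\xi$ and using $\alpha\le\kappa/R$ gives the second.
2. Let $m^*:=\sup(|\xi|+t|\eta|)$. Then $|\eta(t)-\eta(T)|\le m^*\int_t^Ta$. Both $t$ times this bound and its integral over $t$ are at most $\kappa m^*$. This gives the claims with $m^*$ instead of $m$. It also gives $m^*\le Cm+C\kappa m^*$, so $m^*\le Cm$. □

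### 5.2 The comet

Fix $E<0<\ell$ with $4|E|\ell^2<1$. As reference orbits of bodies 1 and 2 we take the ellipse and the parabola
$$\ell^2/r=1+\sqrt{1+4E\ell^2}\,\cos\phi,\qquad \ell^2/r=1+\cos\phi,$$
both with angular momentum $\ell$. Their crossings at $\phi=\mp\pi/2$ define encounters $c_\mp=c_\mp(E,\ell)$ with invariants $(E,\ell)$ and $V\wedge W\ne0$. Between the crossings the parabola lies inside the ellipse, so by the area law body 2 needs less time than body 1. Hence the orbit of $c_-$ has no other encounter.

Let $Q$ be the barycenter of bodies 0 and 1, and $z:=q_2-Q$. Then
$$\ddot x_1=(1+\mu)F(x_1)+\mu G_1,\qquad\ddot z=(1+2\mu)F(z)+\mu G_2 . \tag{5.1}$$
For bounded $x_1$ and large $|z|$ we have $G_1=O(|z|^{-3})$ and $G_2=O(|z|^{-4})$. The operators $\partial_{x_1}$ and $|z|\partial_z$ preserve these bounds.

We use osculating elements for (5.1):

- $\theta$ is the mean longitude of body 1, and $\omega$ its mean motion.
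- $\tau$ is the signed time from the nearest pericentre passage of $z$.
- $S$ collects the energy and eccentricity vector of body 1, and the energy $E_2$, angular momentum $\ell_2$ and pericentre angle of $z$.

Let $S_*$ be the value of $S$ on the reference orbits. Fix a large $R$, so that $|z|\gg|x_1|$ for $|\tau|\ge R$ and $S$ near $S_*$.

**5.2 Lemma (one excursion).** There are a neighbourhood $N$ of $S_*$ and a $C_0\geq1$ such that the following holds for every $A>C_0$ and small $\mu$.

1. An orbit starting on $\{\tau=R\}$ with $S\in N$ and $-A\le E_2/\mu\le-C_0$ returns to $\{\tau=-R\}$. On the way $S$ changes by at most $C_0\mu/2$.
2. Let a tangent vector $(\xi,\eta)=(\delta\theta,\delta S)$ satisfy $|\delta E_2|\ge\max(C_0\mu|\xi|,\sqrt\mu\,|\eta|)$. Then its image satisfies
$$|\tilde\xi|\asymp\mu^{-5/2}|\delta E_2|,\qquad|\tilde\eta|\le\tfrac12C_0\mu|\tilde\xi| .$$

Only the constants in $\asymp$ depend on $A$.

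**Proof:** Scale a state with $|z|=r$ to radius one. Its elements become $rE_2$, $r^{-1/2}\ell_2$, the same pericentre angle, and $r^{-3/2}\tau$. The scaled states lie in a compact set of nearly radial states. On it these elements are smooth local coordinates, with two branches of $\tau$ near the apocentre. It follows that $r\asymp|\tau|^{2/3}$ and
$$\frac{dS}{d\tau}=O\big(\mu|\tau|^{-2}\big),\qquad\frac{d\theta}{d\tau}=\omega(S)+O\big(\mu|\tau|^{-4/3}\big). \tag{5.2}$$
Differentiating the error terms by $\theta$ preserves these bounds. Differentiating them by $S$ costs at most a factor $Cr$.

1. This follows by integrating (5.2), if $C_0$ is large. The osculating period $T(E_2)$ satisfies $T\asymp\mu^{-3/2}$ and $T'\asymp\mu^{-5/2}$ throughout the excursion.

2. On both halves of the excursion, Lemma 5.1 applies to variations at fixed $\tau$, with $t=|\tau|$ and $a=C\mu t^{-2}$. So $\alpha\le C\mu$ and $\kappa\le C\mu|\log\mu|$.

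   On the way out, $\eta$ changes by at most $\frac12|\delta E_2|$ if $C_0$ is large. At the apocentre $|\xi|+T|\eta|=O(\mu^{-2}|\delta E_2|)$.

   There $\tau$ is replaced by $\tau-T(E_2)$. To obtain a variation at fixed new $\tau$, we add $T'\delta E_2$ times the vector field (5.2). This makes $|\xi|\asymp\mu^{-5/2}|\delta E_2|$, and changes $\eta$ by $o(|\delta E_2|)$. Now $|\eta|=O(\mu^2|\xi|)$, so that $T|\eta|=o(|\xi|)$.

   By Lemma 5.1.2, $\tilde\xi=(1+o(1))\xi$ and $|\tilde\eta|\le C\mu|\tilde\xi|$, with $C$ independent of $A$. □

Next we consider the passage from $\tau=-R$ to $\tau=R$. Away from encounters it is a regular perturbation of the decoupled passage. So, in the $C^1$ sense, $S$ changes by $O(\mu)$, $\theta$ changes by $2R\omega+O(\mu)$, and $E_2$ changes by
$$\mu\Delta(\theta,S)+O(\mu^2),\qquad\Delta:=\int_{-R}^R\dot z\cdot G_2\,d\tau\,\Big|_{\mu=0}.$$

Let $\theta_c$ be the initial phase that leads to $c_-$ for $S=S_*$. Near that encounter $G_2=\frac14F(y)+O(1)$. The value $b$ of $y\wedge\dot y$ at closest approach has a simple zero at $\theta_c$. Rescaling time by $|b|$ and using dominated convergence, we get
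$$b\,\Delta(\theta,S_*)\to\frac{V\cdot iW}{2|W|}\ne0\qquad(\theta\to\theta_c).$$
So $\Delta$ tends to $+\infty$ on one side of $\theta_c$ and to $-\infty$ on the other.

By the mean value theorem there are compact intervals $I_\pm\subseteq(\theta_c-1,\theta_c+1)$, free of encounters, and a constant $C_1$ such that
$$2C_0\le\pm\Delta\le C_1,\qquad|\partial_\theta\Delta|\ge3C_0\qquad\text{on }I_\pm\times N, \tag{5.3}$$
after shrinking $N$. We set $A:=2C_1+10C_0$.

**5.3 Definition.** A **comet curve** is a graph $\theta\mapsto S(\theta)\in N$ in $\{\tau=-R\}$, over $|\theta-\theta_c|\le1$, with $|S'|\le C_0\mu$ and $-A\le E_2/\mu\le-C_0$.

**5.4 Lemma (branching).** For small $\mu$, every comet curve with values in a fixed compact subset of the interior of $N$ generates at least $\mu^{-3/2}/C$ comet curves, from disjoint parameter intervals. The stretching is $\asymp\mu^{-3/2}$, and $S$ changes by $O(\mu)$.

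**Proof:** Restrict the curve to $I_-$ if $E_2(\theta_c)\ge-A\mu/2$, and to $I_+$ otherwise. By (5.3), at $\tau=R$ the value of $E_2/\mu$ lies within $o(1)$ of $[-A+2C_0,-3C_0]$. There the tangent vector has
$$\xi=1+O(\mu),\qquad \eta=O(\mu),\qquad |\delta E_2|\ge(2C_0-o(1))\mu .$$
By Lemma 5.2 the image on $\{\tau=-R\}$ is a graph over a $\theta$-interval of length $\asymp\mu^{-3/2}$. Its slope is at most $C_0\mu/2$, and $E_2/\mu\in[-A+C_0,-2C_0]$ on it. As $\theta$ is an angle, the claim follows. □

**5.5 Proposition (loop).** Let $c$ be an encounter with $E<0<\ell$ and $4|E|\ell^2<1$, and let $U$ be a neighbourhood of $c_-(E,\ell)$. There are $\epsilon,\nu>0$ such that the following holds for every $\epsilon'>0$, small $\mu$ and every integer $0\le K\le\nu/\mu$.

Each $\epsilon$-fan near $c$ generates at least $(\mu^{-3/2}/C)^K$ many $\epsilon'$-fans with centres in $U$, from disjoint parameter sets. The stretching is at most $e^{C/\mu}(C\mu^{-3/2})^K$.

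**Proof:**

- *Exit.* The segment $\{S=S_*,\tau=-R\}$ leads transversally to $c_-$. By Lemma 3.2 there is a small $\rho>0$ such that every comet curve with $|S-S_*|\le2\rho$ generates an $\epsilon'$-fan with centre in $U$.

- *Entry.* By Proposition 4.5, $c\rightsquigarrow c'=(s',\beta')$ for an elliptic $c'$ whose site is as close as we like to that of $c_+$. The function $\beta^+\mapsto E_2(s',\beta^+)$ has a simple zero near the angle of $c_+$. This zero is not in $\beta'+\pi\mathbb Z$, since $c'$ is elliptic.

  By Lemma 3.1, a sufficiently accurate fan near $c'$ therefore yields a curve on $\{\tau=R\}$ with bounded tangent, on which $|S-S_*|\le\rho/2$ and $E_2$ passes through zero with $|\delta E_2|\ge1/C$. Apply Lemma 5.2 to its piece with $|E_2/\mu+A/2|\le1$. This generates a comet curve with $|S-S_*|\le\rho$, with stretching $\asymp\mu^{-5/2}$.

- *Branching.* Between entry and exit we apply Lemma 5.4 $K$ times. For small $\nu$ this moves $S$ by at most $\rho$. □

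## 6 Reflection by the fourth body

### 6.1 Capture

We cannot control the phase of body 1 at the moment when body 2 returns. So capture has to work for every phase.

A **front** is a family of decoupled motions, parametrised by $\ell_2\in[-2,2]$, of the following kind.

- Body 1 performs one fixed counterclockwise motion on the unit circle.
- Body 2 comes from one fixed direction with asymptotic speed 1 and angular momentum $\ell_2$. Its radius obeys $r+t+1-\log(2r)\to0$ as $t\to-\infty$.

We identify a front with the curve in which it enters $\{|z|=10\}$. The fronts form a compact family, parametrised by two angles.

**6.1 Lemma (asymptotic directions).** Consider an encounter at which body 1 moves counterclockwise on the unit circle. Assume that $E_2=w^2/2$ with $w$ near 1, and that $\ell_2^2<2+w^2$. Then both asymptotic directions of body 2 have non-zero derivative with respect to $\beta$, at fixed site.

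**Proof:** Let $\psi$ be the polar angle of body 2, measured from the direction it comes from. Its orbit is $\ell_2^2/r=1-\cos\psi+\ell_2w\sin\psi$. For $r=1$ and a suitable choice of $\psi$ modulo $4\pi$, this means
$$\ell_2=\sin\tfrac\psi2\,\Big(w\cos\tfrac\psi2+\sqrt{2+w^2\cos^2\tfrac\psi2}\Big).$$
So at fixed $\psi$ we have
$$\Big|\frac{\partial\ell_2}{\partial E_2}\Big|\le\frac1{2w}\Big(1+\frac w{\sqrt{2+w^2}}\Big)<1 .$$
On the other hand, $\dot x_1=ix$ implies $\partial_\beta E_2=\partial_\beta\ell_2=x\cdot W$. This is half the radial velocity of body 2, so it is non-zero. Hence $\partial_\beta\psi\neq0$. Time reversal of body 2 gives the claim for the outgoing direction. □

**6.2 Lemma (capture).** There are a $\rho>0$ and a compact, rotation invariant set $\mathcal A$ of encounters with $0<2\ell<1+\sqrt3$ such that the following holds for every $\epsilon'>0$ and small $\mu$.

Every curve that is $\rho$-close in $C^1$ to a front generates an $\epsilon'$-fan with centre in $\mathcal A$.

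**Proof:** By Lemma 3.2 and compactness, it suffices to show that every front leads transversally to an encounter with $-1<\ell_2<\sqrt3$.

- *Existence.* With $e^2=1+\ell_2^2$ and the hyperbolic anomaly $\vartheta$, body 2 moves according to
$$r=e\cosh\vartheta-1,\qquad t=e\sinh\vartheta-\vartheta+\log e .$$
It leaves the unit disc at time $t=v+\log(2-v)$, where $v:=\sqrt{3-\ell_2^2}$.

  The angle $\psi$ of the exit point is continuous in $\ell_2$. For $\ell_2=\sqrt3,\,1,\,0,\,-1$ it equals $\frac{2\pi}3,\,\frac{5\pi}4,\,2\pi,\,\frac{11\pi}4$. So as $\ell_2$ goes from $\sqrt3$ to $-1$, the function $\psi-t$ changes by
$$\tfrac{25}{12}\pi-\sqrt2-\log\big(1-\tfrac1{\sqrt2}\big)>2\pi+0.26-0.19>2\pi .$$
Whatever the phase of body 1, some $\ell_2\in(-1,\sqrt3)$ therefore gives an encounter. We take the first encounter on that orbit.

- *Transversality.* Let $\zeta:=\partial z/\partial\ell_2$ be the Jacobi field of the front. As $t\to-\infty$, it tends to a non-zero vector perpendicular to the incoming velocity, and $t\dot\zeta\to0$. Let $\chi$ be the Jacobi field of body 2 with $\chi=0$ and $\dot\chi=iW$ at the encounter.

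  The Wronskian $\zeta\cdot\dot\chi-\dot\zeta\cdot\chi$ is constant. By Lemma 6.1 its limit at $-\infty$ is non-zero. At the encounter it equals $\zeta\cdot iW$. So $\zeta$ is not parallel to $W$. □

The bound $\ell>0$ makes Section 4 applicable after capture. The strict bound $2\ell<1+\sqrt3$ leaves room for a smaller circle, and so for a gain of energy.

### 6.2 The fourth body as a perturbation

Choose $\delta_0\in(0,\frac14)$ with $3\delta_0\le2\ell\le1+\sqrt3-3\delta_0$ on $\mathcal A$. Then choose $\lambda\in(1,2)$ with
$$\lambda(1+\sqrt3-2\delta_0)\le1+\sqrt3-\delta_0 ,$$
and set $u_+:=3\lambda/(\lambda-1)$. These constants do not depend on $M$. From now on $M$ is large, and
$$\Lambda:=\Big\{(E,\ell)\ \Big|\ \tfrac1{8M}\le-E\le\tfrac{u_+^2}M,\quad2\delta_0\le2\ell\le1+\sqrt3-2\delta_0\Big\}.$$
On $\Lambda$ we have $4|E|\ell^2<1$.

Let $X$ be the position of body 3 relative to the barycenter of the inner system. Set $L:=|X|$ and $u:=M|\dot X|$. A curve of four-body states is called a fan, or a comet curve, if its inner part is one. It is **remote** if
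$$L\ge L_0,\qquad X\cdot\dot X>0,\qquad|X\wedge\dot X|\le\sqrt L,\qquad\tfrac12\le u\le2u_+ \tag{6.1}$$
and if the derivatives along the curve satisfy
$$|X'|\le\Gamma,\qquad|\dot X'|\le\mu . \tag{6.2}$$
The constant $\Gamma$ is chosen after $\mu$, and $L_0$ is chosen last.

**6.3 Lemma (persistence).** Fix finitely many instances of Propositions 4.5 and 5.5 and of Lemma 6.2, and a small $\mu$. For large $\Gamma$ and then large $L_0$, they remain true for remote curves of the four-body problem, and the generated curves satisfy (6.2).

Along any succession of them, $\dot X$, $\arg X$, $E^\mu$ and $\ell^\mu$ change by $o(1)$ as $L_0\to\infty$.

**Proof:** These constructions consist of three kinds of steps: Lemma 3.2, the entry in Proposition 5.5, and Lemma 5.4. For fixed $\mu$, the inner orbit segments of a step form a relatively compact family and end on a transversal section. Their duration and its derivative are bounded by $C_\mu$, and the stretching is at least 4.

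The conclusions hold with a margin. For comet curves this was shown in the proof of Lemma 5.4. For Lemma 3.2 we use $\epsilon'/2$ and a smaller $U$.

Body 3 perturbs the inner equations by $O(L^{-3})$, and $\ddot X=O(L^{-2})$, both in $C^1$. So for large $L_0$ the conclusions persist, with stretching at least 2. On the new curve
$$|X'|\le\tfrac12(\Gamma+C_\mu),\qquad|\dot X'|\le\tfrac12\big(\mu+o(1)\big).$$
This gives (6.2) if $\Gamma\ge C_\mu$.

Finally, $L$ grows linearly in time, so the perturbations are summable over all steps. By (6.1) the total change of $\arg X$ is $O(L_0^{-1/2})$. □

### 6.3 The flight

For $(E,\ell)\in\Lambda$ we define the **ejection encounter** $c_e(E,\ell)$ as follows. Body 1 moves counterclockwise on the circle of radius $\lambda^{-2}$. Body 2 crosses that circle outwards, with
$$E_2=2E+\lambda^2/2,\qquad \ell_2=2\ell-1/\lambda ,$$
and escapes in the direction of the positive real axis.

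After the scaling (2.1) the circle has radius one. Body 2 then has asymptotic speed $1+O(1/M)$ and angular momentum $2\lambda\ell-1\in(-1,\sqrt3-\delta_0]$. So for large $M$ the encounter $c_e$ exists, and Lemma 6.1 applies to it.

**6.4 Proposition (flight).** Let $M$ be large and $(E,\ell)\in\Lambda$. For every elliptic $c'$ whose site is close enough to that of $c_e(E,\ell)$, there is an $\epsilon>0$ such that the following holds for small $\mu$, large $\Gamma$ and large $L_0$.

Every remote $\epsilon$-fan near $c'$ with $|\arg X|\le\epsilon$ generates a curve which, after the scaling (2.1), satisfies (6.2) and is $\rho$-close in $C^1$ to a front. Here $\rho$ is the constant of Lemma 6.2. In terms of the initial values of $L$ and $u$:

1. The stretching is at most $C_\mu L^2$.
2. The flight lasts between $L/2$ and $3L$. During it $L+\frac u{2M}t\le|X(t)|\le(1+C/M)L$, with $C$ independent of $M$.
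3. After scaling, the new value of $u$ differs from $2+u/\lambda$ by less than $\frac12$.

**Proof:** Let $d$ be the minimal distance between the three points $Q,q_2,q_3$. Let $S_1$ denote the elements of body 1 other than $\theta$. For large $d$, the accelerations of the three points are $O(d^{-2})$, while $\dot S_1$ and $\dot\theta-\omega$ are $O(d^{-3})$. The first derivatives of all these terms are $O(d^{-3})$, uniformly in $\mu$.

Let $\xi$ be the variation of the three positions and of $\theta$. Let $\eta$ be the variation of the three velocities and of $S_1$. Wherever $d\asymp t\ge R$, Lemma 5.1 applies with $a=Ct^{-3}$. So $\alpha=O(R^{-2})$ and $\kappa=O(R^{-1})$. In this proof $R$ is a free large parameter.

- *Ejection.* First omit body 3. By Lemma 5.1.1, $\dot z$ converges in $C^1$ to a limit $w^+$, uniformly in $\mu$. By Lemma 3.1, $w^+$ is $C^1$-close to its decoupled value.

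  By Lemma 6.1 we can thus choose a short interval $I$ around the angle of $c_e$ on which $|\partial\arg w^+/\partial\beta^+|\ge1/C$, and at whose ends $\arg w^+-\arg X$ has opposite signs. On $I$, the elements $S_1$ and the speed $|w^+|$ are as close as we like to their values for $c_e$. As $c'$ is elliptic, $I$ lies in the domain of the fan.

- *Aiming.* Now fix $\mu$ and let $L_0\to\infty$. Along a free flight, $d$ grows and then falls at a linear rate. So between two moments with $d=R$, the velocities and $S_1$ change by $O(1/R)$. On the scale $L$ the three points therefore converge to uniform motions.

  As in Lemma 3.2, the relative angular momentum $b$ of bodies 2 and 3 at closest approach is continuous on $I$. At the ends of $I$ it has order $L$ and opposite signs. We pass to a subinterval on which $b$ runs through $[-b_0,b_0]$, with $b_0=b_0(\mu)$ small.

  There, in the limit, the three points move on a common axis until the bounce, and the bounce is a Kepler scattering by an angle near $\pi$. The two ends of the subinterval send body 2 back on opposite sides of the axis.

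  Evaluate $\ell_2=z\wedge\dot z$ when $|z|$ drops to $10\lambda^{-2}$, or at the minimum of $|z|$ if it does not drop that far. This function is again continuous, of order $L$ and of opposite signs at the ends. We pass to a subinterval on which $\lambda\ell_2$ runs through $[-2,2]$. On it $b\to0$, so the bounce is head-on in the limit.

  By the law of elastic collision, $|\dot X|$ changes from $u/M$ to
$$\frac{2|w^+|+(M-1)u/M}{M+1}+O(\mu),$$
and body 2 returns with speed $|w^+|+O(1/M)$. As $|w^+|$ is close to $\lambda$, Parts 2 and 3 follow.

- *Derivative on the way out.* We follow the derivative $(\xi,\eta)$ with respect to $\beta^+$ along the selected orbits. Here $o(1)$ refers to $L_0\to\infty$ followed by $R\to\infty$.

  When $|z|$ first equals $R$, we have $\xi=O(R)$ and $\eta=\eta_1=O(1)$. By the first step and (6.2), the component of $\delta(\dot q_2-\dot q_3)$ perpendicular to the axis is bounded away from zero.

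  Apply Part 1 of Lemma 5.1 to the first half of the way, and Part 2 to the second half. When $|q_2-q_3|$ has dropped to $R$, we get
$$\xi=\int D\,\eta_1\,dt+o(L),\qquad\eta=\eta_1+O(L/R^2).$$
So, along subsequences, $(\xi,\eta)/L$ converges near the bounce to a solution of the linearised limit problem. In that problem the pairs $(0,1)$ and $(2,3)$ are independent two-body systems. For $t\to-\infty$ the solution has $t\eta\to0$, and $\xi$ has a limit in which the perpendicular component of $\delta(q_2-q_3)$ is non-zero.

  By Lemma 5.1.2 such a solution is determined by the limit of $\xi$. So it is a sum of translations, time shifts of the two pairs, and a non-zero variation of the impact parameter of the pair $(2,3)$. Only the last term affects the outgoing $\eta$.

  At a head-on bounce this term produces a value $\eta_2$ with $\delta\dot Q=0$ and $\delta S_1=0$, in which $\delta\dot q_2$ is non-zero and perpendicular to the axis. When $|q_2-q_3|$ equals $R$ again, $\xi=O(LR)$ and $\eta=L(\eta_2+o(1))$.

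- *Derivative on the way back.* We repeat this argument. Along subsequences, $(\xi,\eta)/L^2$ converges near the arrival to a solution of the linearised inner problem, together with a constant variation of $X$. For $t\to-\infty$ this solution has $t\eta\to0$ and $\delta\theta\to0$, while $\delta z$ tends to a non-zero vector perpendicular to the axis. Normalise that vector to length one. Then $\delta\dot X=0$ and $|\delta X|\le C$, with $C$ independent of $\Gamma$.

  Lemma 5.1.2 holds uniformly in $\mu$. So for small $\mu$ the normalised solution is close, on the section $|z|=10\lambda^{-2}$, to the decoupled one with the same asymptotics. The latter varies only the impact parameter of body 2, as the tangent of a front does.

  Thus, after scaling, the generated curve is a graph over $\ell_2\in[-2,2]$. Its elements $S_1$, its speed and its tangent are as close as we like to those of a front. So it is $\rho$-close to a front in $C^1$. Part 1 and (6.2) follow as well. □

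## 7 Hausdorff dimension

**7.1 Theorem (dimension of the singular set).** There is an $M_0$ such that for every $M\ge M_0$ there are $C,\mu_0>0$ with the following property. For the planar four-body problem with masses $1,\mu,\mu,M\mu$, where $0<\mu<\mu_0$, and for every $h\in\mathbb R$,
$$\dim_H(\mathrm{NC}\cap\Sigma_h)\ge11-\frac C{|\log\mu|},\qquad\dim_H(\mathrm{SH}\cap\Sigma_h)\ge11-\frac C{|\log\mu|}.$$
In the 12-dimensional phase space, $\mathrm{NC}$ and $\mathrm{SH}$ have dimension at least $12-C/|\log\mu|$.

**Proof:** By scaling we assume $|h|\le\mu^2$.

1. *Uniform constants.* Let $\mathcal N$ be a compact, rotation invariant neighbourhood of $c_-(\Lambda)$ in the space of encounters. Set
$$\mathcal K:=\{c\in\mathcal A\cup\mathcal N\mid(E,\ell)\in\Lambda\}.$$
For every $c\in\mathcal K$ we have two operations on remote fans near $c$.

   - A *loop* is given by Proposition 5.5, with $U=\mathcal N$.
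   - For a *flight* we rotate so that $X$ is nearly real and positive. We steer towards $c_e$ by Proposition 4.5, apply Proposition 6.4, scale by (2.1), and apply Lemma 6.2.

   As $\mathcal K$ is compact, finitely many $c$ suffice, and there are common values of $\epsilon$ and $\nu$. We take $\epsilon$ small and $\epsilon':=\epsilon$. Then we choose $\mu$, $\Gamma$ and $L_0$ in this order, and set $K:=\lfloor\nu/\mu\rfloor$. A remote $\epsilon$-fan with centre in $\mathcal K$ is called *standard*.

   A loop produces $\mathsf N$ fans with stretching at most $\mathsf S$, where
$$\mathsf N:=\big\lceil(\mu^{-3/2}/C)^K\big\rceil,\qquad\mathsf S:=e^{C/\mu}(C\mu^{-3/2})^K .$$
Since $K\asymp1/\mu$,
$$d_\mu:=\frac{\log\mathsf N}{\log\mathsf S}\ge1-\frac C{|\log\mu|}. \tag{7.1}$$

2. *Initial fans.* Take $\tilde c$ near $c_-(-1/M,1/2)$, $X$ near $2L_0$, and a value of $X\wedge\dot X$ in $(-1,1)$. Along the curve $\beta^+\mapsto\pi_\mu(\tilde c,\beta^+)$ we determine the positive radial part of $\dot X$ by $H=h$. Conservation of energy reads
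$$E^\mu=-\frac{u^2}{4M}+O(\mu)+O(C_\mu/L). \tag{7.2}$$
So $u$ is near 2. The derivative of $E^\mu$ along the curve is $O(\mu^2)$, which gives (6.2). Hence these curves are standard fans.

   The nine parameters $(\tilde c,X,X\wedge\dot X)$, the flow time and $\beta^+$ are local coordinates on $\Sigma_h$.

3. *Stages.* Stage $n\ge0$ consists of $J_n$ loops followed by one flight. We take $J_n:=(n+1)^2$ for $\mathrm{NC}$, and $J_n:=\lceil\lambda^{3n}\rceil$ for $\mathrm{SH}$. We check by induction that all resulting fans are standard.

   By Lemma 6.3, Proposition 6.4.3 and the identity $u_+-u_+/\lambda=3$, we always have $u\in[1,u_+]$. Scaling decreases $|h|$, so (7.2) remains valid. Up to small errors, $\ell^\mu$ keeps the value it had initially or at the last capture. Thus $(E^\mu,\ell^\mu)$ stays in $\Lambda$, at a fixed distance from its boundary. So the centres of our fans lie in $\mathcal K$.

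   In stage $n$ we have $L\ge\lambda^{2n}L_0$. Conservation of total angular momentum gives $|X\wedge\dot X|\le C\lambda^n\le\sqrt L$. So (6.1) holds as well.

4. *Escape.* Consider an orbit that passes through all stages. Let $L_n$ be the scaled value of $L$ at the beginning of stage $n$. By Proposition 6.4.2,
$$\lambda^2\big(1+\tfrac1{4M}\big)L_n\le L_{n+1}\le\lambda^2(1+C/M)\,(L_n+C_\mu J_n). \tag{7.3}$$
In the original units, stage $n$ begins at a time $t_n$ and lasts at most $C_\mu\lambda^{-3n}(L_n+J_n)$. During it
$$|X(t)|\ge|X(t_n)|+\frac{\lambda^n}{4M}(t-t_n). \tag{7.4}$$
By (7.3) and (7.4), $|X(t)|\to\infty$.

   - Let $J_n=(n+1)^2$. Then $L_n\le C_\mu\lambda^{2n}(1+C/M)^n$. For large $M$ we have $1+C/M<\lambda$, so the total time is finite.
   - Let $J_n=\lceil\lambda^{3n}\rceil$. Every loop takes at least one scaled unit of time, so $t_n\to\infty$. Then (7.4) gives $|X(t)|/t\to\infty$.

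5. *Dimension in one fan.* Fix an initial fan and number the operations by $i=1,2,\dots$. Operation $i$ produces $n_i$ fans from each fan, with stretching at most $s_i$. For a loop, $(n_i,s_i)=(\mathsf N,\mathsf S)$. For the flight of stage $n$, Proposition 6.4.1 and (7.3) allow $(n_i,s_i)=(1,C_\mu^{n+1})$.

   After $i$ operations we have $n_1\cdots n_i$ disjoint compact sets of initial parameters. Each consists of two intervals of length at least $r_i:=(s_1\cdots s_i)^{-1}$. These sets are nested. Their limit set $\mathcal C$ carries a probability measure that gives equal mass to the sets of each level.

   An interval of length in $[r_{i+1},r_i)$ meets at most two sets of level $i$. By the mass distribution principle,
$$\dim_H\mathcal C\ge\liminf_{i\to\infty}\frac{\log(n_1\cdots n_i)}{\log(s_1\cdots s_{i+1})}.$$
The flights up to stage $n$ contribute $O(n^2)$ to the denominator. The number of loops before stage $n$ grows at least like $n^3$. So the right hand side equals $d_\mu$.

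6. *Dimension in $\Sigma_h$.* Let $\mathcal Z\subseteq\Sigma_h$ be the set of points in the coordinate patch of Step 2 whose parameter $\beta^+$ lies in the set $\mathcal C$ of their fan. We use the following inequality [Ma, Theorem 7.7]. For a subset $\mathcal Z$ of Euclidean space, a Lipschitz map $f:\mathcal Z\to\mathbb R^m$ and $d\ge0$, the Hausdorff measures satisfy
$$\int^*\mathscr H^d\big(f^{-1}(p)\big)\,dp\le C\,\mathscr H^{d+m}(\mathcal Z).$$
We apply it to the projection onto the ten coordinates other than $\beta^+$. By Step 5 it gives $\dim_H\mathcal Z\ge10+d_\mu$.

   So far binary collisions were regularised. The points of $\mathcal Z$ whose forward orbit contains one form a set of dimension at most $10<10+d_\mu$. Removing them does not change the dimension of $\mathcal Z$. By Step 4 the remaining points belong to $\mathrm{NC}$, respectively to $\mathrm{SH}$.

   With (7.1) this proves the claim on $\Sigma_h$. The same inequality, applied locally to $f=H$, gives the claim in phase space. □

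**7.2 Remarks (scope of Theorem 7.1).**

1. For small $\mu$, neither $\mathrm{NC}$ nor $\mathrm{SH}$ is contained in a countable union of hypersurfaces.
2. The theorem does not decide Simon's problem. It shows that in the plane no codimension bound valid for all masses can be used to solve it.
3. We do not know whether $\mathrm{NC}$ has exactly full dimension for some fixed masses. The proof uses planarity, since a single parameter then suffices to aim body 2 at a target. It makes no claim about the codimension in the spatial problem. ◇
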